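\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\allowdisplaybreaks

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\HL}{\mathcal{T}}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\avg}{\operatorname*{avg}}
\newcommand{\av}[1]{\langle #1 \rangle}

\begin{document}

\title[Hydrodynamic limit through weak shocks]
{Global-in-time hydrodynamic limit through weak shocks for non-attractive exclusion processes with arbitrary flux}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 60K35, 82C22, 35L65, 35F21}

\keywords{Exclusion process with speed change, hydrodynamic limit, Euler scaling, non-convex flux, entropy solution}

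\begin{abstract}
The Euler-scale hydrodynamic limit is derived, beyond the formation of shocks, for one-dimensional exclusion processes with finite-range speed change and Bernoulli invariant measures. Earlier results past the shock time require either a monotone dynamics or an artificial viscosity that diverges with the system size. In this work the rates are fixed, no monotonicity is assumed, and the flux $f$ need not be convex or concave. We first show that, for arbitrary initial laws, every limit point is a weak solution of $u_t+f(u)_x=0$. We then show that, if $f''(a)\neq0$ and the initial profile is uniformly close to the density $a$, the empirical density converges to the Kruzhkov solution for any final time. The required closeness depends only on the rates and on $a$. The key estimate computes the current at a smoothed maximum of the height function, up to an error controlled by the entropy dissipation. An \textit{a~priori} assumption at one macroscopic length scale is then recovered at half that scale, and an induction shows that the limit never leaves the region where the flux is genuinely nonlinear.
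\end{abstract}

\maketitle

\section{Introduction}

Driven lattice gases are the basic microscopic models for transport far from equilibrium \cite{KLS,KL}. Particles jump on a lattice, with at most one particle per site and with rates that depend on the nearby configuration. If space and time are rescaled by the same large factor $N$, the particle density is expected to solve
\begin{equation}\label{eq:cl}
 u_t+f(u)_x=0,
\end{equation}
in which $f(\rho)$ is the equilibrium current at density $\rho$. Solutions of \eqref{eq:cl} develop shocks, after which weak solutions are not unique. The natural candidate for the limit is the entropy solution of Kruzhkov \cite{Kr}.

This limit is well understood for monotone dynamics. Rezakhanlou \cite{Re91} proved it for attractive exclusion and zero-range processes, and attractive systems with a general flux are treated in \cite{BGRS}; see \cite{SSS} for a recent application. Growth models that preserve the order of height functions are covered by \cite{Re01}. All these proofs use an order-preserving coupling, which most choices of the rates do not admit.

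Without monotonicity, the relative entropy method of Yau \cite{Yau} applies to a wide class of models \cite{TV}, but only while the solution is smooth. The stochastic compensated compactness method of Fritz and T\'oth \cite{FT} and Fritz and Nagy \cite{FN} does go past the shock time. However, it needs a symmetric part of the generator that is accelerated by a factor much larger than $N^{1/2}$, so that the microscopic model changes with $N$. For a fixed non-attractive model, the limit for all times is a long-standing open problem; see the recent notes \cite[Section 6.3]{Se}.

There are two difficulties. First, the entropy dissipation directly controls density fluctuations only on blocks of fewer than $N^{1/2}$ sites. Oscillations of larger wavelength leave a measure-valued solution in the limit, and not a weak one. Second, the particle system supplies only one entropy inequality. One inequality selects the Kruzhkov solution if $f$ is convex \cite{Pa,DOW,CC}, but not in general \cite{LeF}, and simple lattice gases have non-convex fluxes. A restriction to small data does not by itself remove this difficulty. There is no maximum principle, and the entropy released at a weak shock could conceivably feed a thin non-classical wave of large amplitude.

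In this article, we consider finite-range exclusion processes on the discrete torus with Bernoulli invariant measures, and prove two results. For arbitrary flux and arbitrary initial laws, every limit point is a weak solution of \eqref{eq:cl} (Theorem~\ref{thm:weak}). If $f''(a)\ne0$ and the initial profile lies within a fixed distance $\varepsilon_0$ of the density $a$, the limit is the Kruzhkov solution for all times (Theorem~\ref{thm:main}). The flux is a polynomial, so the condition $f''(a)\neq0$ excludes only finitely many densities, unless $f$ vanishes identically. To our knowledge, these are the first results past the shock time for fixed rates without monotonicity. For large data we do not identify which weak solution occurs.

The analysis is based on the height function. We show that a maximum or a minimum of the height, measured against any smooth profile, moves at the speed predicted by \eqref{eq:cl} unless entropy is dissipated nearby. This gives the first result. For the second, we make an \textit{a~priori} assumption that the density is close to $a$, in mean square, above a certain macroscopic length scale. Large excursions below that scale can then be charged to the dissipation. A weighted entropy estimate recovers the assumption at half the scale, so that an induction applies.

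Several ingredients come from earlier work. The use of Dirichlet forms goes back to \cite{GPV}, the identification of microscopic and macroscopic entropy to \cite{Ko}, and the entropy balance for perturbed path laws to \cite{Je,Va}. The fact that the thermodynamic entropy is a Lax entropy is taken from \cite{TV}. Testing an entropy inequality with a function of the height, which produces the bilinear form of Tartar \cite{Ta}, is the device of \cite{DOW}. Our smoothed maximum plays a role similar to the adjoint measure in \cite{Ev10}, and the descent through scales is in the spirit of \cite{AL}.

The paper is organized as follows. Section~\ref{sec:model} introduces the model and states three preliminary estimates. The limit equation for arbitrary data is derived in Section~\ref{sec:weak}, and the global-in-time convergence analysis is carried out in Section~\ref{sec:main}. Section~\ref{sec:conclusion} contains concluding remarks. The preliminary estimates are proved in two appendices.

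\section{The particle system and a few preliminary estimates}\label{sec:model}

\subsection{The lattice gas and its height function}

Let $\T_N=\mathbb Z/N\mathbb Z$ and $\eta\in\{0,1\}^{\T_N}$. We write $\eta^{x,y}$ for the configuration with $\eta_x$ and $\eta_y$ exchanged, $(\tau_x\eta)_y=\eta_{x+y}$, and $\tau_xF(\eta)=F(\tau_x\eta)$. The process $\eta(t)$ is generated by $N\mathcal L$, where
\[
 \mathcal LF(\eta)=\sum_{x\in\T_N}\sum_{z=1}^R c_z(\tau_x\eta)\big(F(\eta^{x,x+z})-F(\eta)\big).
\]
The rates $c_z\ge0$ are independent of $N$, depend only on $\eta_{-R},\dots,\eta_R$, and vanish if $\eta_0=\eta_z$. Two hypotheses are in force throughout:
\begin{itemize}
\item[(H1)] $c_1(\eta)+c_1(\eta^{0,1})>0$ whenever $\eta_0\ne\eta_1$;
\item[(H2)] the uniform measure $\pi$ on $\{0,1\}^{\T_N}$ is invariant for all large $N$.
\end{itemize}
Since particles are conserved, (H2) is equivalent to the invariance of all Bernoulli product measures $\pi_\rho$. For a local function $F$, the polynomial $\int F\,d\pi_\rho$ is denoted by $\bar F(\rho)$. The current across the bond $(0,1)$ and the flux are
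\[
 j=\sum_{z=1}^R\ \sum_{-z<x\le0}\tau_x\big[c_z(\eta)(\eta_0-\eta_z)\big],\qquad f=\bar\jmath .
\]

For example, take $R=2$, $c_2=0$ and $c_1=\eta_0(1-\eta_1)\big(1+\kappa(\eta_{-1}+\eta_2)\big)$, with $\kappa>-\frac12$. Both hypotheses hold, and the process is not attractive if $\kappa\neq0$. Its flux $f(\rho)=\rho(1-\rho)(1+2\kappa\rho)$ has an inflection point in $(0,1)$ if $\kappa>\frac12$ or $\kappa<-\frac14$.

The height $H(t,y)$, $y\in\mathbb Z$, is defined by $H(0,0)=0$ and $H(t,y)-H(t,y-1)=\eta_y(t)$, with the rule that $H(t,y)$ decreases (increases) by one when a particle crosses the bond $(y,y+1)$ to the right (left). Thus $\mathcal LH(y)=-\tau_yj$. We set $h^N(t,x)=N^{-1}H(t,Nx)$, with linear interpolation in $x$, and fix a final time $T\ge1$. Each $H(\cdot,y)$ makes unit jumps at rate $O(N)$. Hence the laws of $h^N$ are tight for locally uniform convergence on $[0,T]\times\R$, and every limit law is concentrated on Lipschitz functions with $0\le h_x\le1$ and $|h_t|\le C$.

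The initial law is arbitrary, except where we impose the following condition:
\begin{itemize}
\item[(I)] the $\eta_x(0)$ are independent with means $N\int_{(x-1)/N}^{x/N}u_0$, where $u_0$ is measurable and $1$-periodic, with values in a compact subset of $(0,1)$.
\end{itemize}

\subsection{Reduction to a deterministic limit point}

Fix a limit law, a subsequence converging to it, and a function $h$ in its support. We call $h$ a \emph{limit point}. There are $\delta_N\to0$ such that the events
\[
 A_N=\big\{|h^N-h|\le\delta_N\ \text{on }[0,T]\times[-1,1]\big\}
\]
have probability at least $1/\log N$ for large $N$. From now on, $\E$ denotes expectation \emph{conditioned on $A_N$}. Under the conditioned law, $h^N\to h$ locally uniformly. Moreover, if $M_N$ is a random variable on the original space, then
\begin{equation}\label{eq:mart}
 \text{second moment of $M_N$}=O(1/N)\quad\Longrightarrow\quad \E|M_N|\to0 .
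\end{equation}

For an interval $\Lambda\subset\T_N$, or for $\Lambda=\T_N$, let $g_\Lambda(t)$ be the density, with respect to $\pi$, of the conditioned law of $(\eta_x(t))_{x\in\Lambda}$. Its Dirichlet form is
\[
 \D_\Lambda(t)=\sum_{x:\ x,x+1\in\Lambda}\int\Big(\sqrt{g_\Lambda(\eta^{x,x+1})}-\sqrt{g_\Lambda(\eta)}\Big)^2d\pi .
\]
The thermodynamic entropy and its flux are the continuous functions on $[0,1]$ given by
\[
 S(\rho)=\rho\log(2\rho)+(1-\rho)\log(2-2\rho),\qquad q(\rho)=\int_{1/2}^\rho S'f' .
\]
Rectangles and squares in the $(t,x)$ plane are closed and parallel to the axes. The square concentric with $Q$ and $k$ times as large is $kQ$, and $\avg_Q$ is the average over $Q$. Constants $C,c>0$ depend only on the rates, unless stated otherwise.

\subsection{A few preliminary estimates}

The first estimate is proved in Appendix~\ref{app:A}, and the other two in Appendix~\ref{app:B}.

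\begin{proposition}\label{prop:entropy}
Along a further subsequence, there is a measurable family of probability measures $\nu_{t,x}$ on $[0,1]$, periodic in $x$, with the following properties. We write $\av{\phi}=\int\phi(\rho)\,d\nu_{t,x}(\rho)$.

{\rm(a)} For every local function $F$ and every continuous periodic $\psi$,
\[
 \frac1N\sum_{x\in\T_N}\int_0^T\psi\Big(t,\frac xN\Big)\E\,\tau_xF(\eta(t))\,dt\to\int_0^T\!\!\int_0^1\psi\,\av{\bar F}\,dx\,dt .
\]
Moreover, $u:=h_x=\av\rho$ and $h_t=-\av f$ almost everywhere.

{\rm(b)} The distribution $m=-\partial_t\av S-\partial_x\av q$ is a nonnegative measure on $(0,T)\times\R$. If $Q=[t_1,t_2]\times[x_1,x_2]\subset(0,T)\times\R$ and $x_2-x_1\le\frac12$, then
\begin{equation}\label{eq:Dm}
 \limsup_{N\to\infty}\int_{t_1}^{t_2}\D_{[Nx_1,Nx_2]}(t)\,dt\le C\,m(Q).
\end{equation}

{\rm(c)} For every Lipschitz $\varphi\ge0$ with compact support, and almost all $s<t$,
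\begin{equation}\label{eq:ent}
 \int\varphi\av S\,dx\Big|_s^t+\int_{(s,t)\times\R}\varphi\,dm\le\int_s^t\!\!\int\big(\varphi_t\av S+\varphi_x\av q\big).
\end{equation}
Under {\rm(I)}, this also holds for $s=0$, with $\av S=S(u_0)$ at time $0$.
\end{proposition}

\begin{proposition}\label{prop:max}
Let $Q$ be as in \eqref{eq:Dm}, $\Delta=t_2-t_1$ and $\zeta\in C^1(Q)$. Let $M(t)$ be either the maximum or the minimum of $(h-\zeta)(t,\cdot)$ on $[x_1,x_2]$. Assume that it is not attained at $x_1$ or $x_2$ for any $t\in[t_1,t_2]$. Then there is a number $\Gamma_0$ in the range of $\zeta_t+f(\zeta_x)$ on $Q$, possibly depending on $\theta\in(0,1)$, such that
\[
 \big|M(t_2)-M(t_1)+\Gamma_0\Delta\big|\le C\Big(\theta\Delta+\big(\Delta\,m(Q)/\theta\big)^{1/2}\Big).
\]
Here $\theta$ is arbitrary, and $C$ also depends on a bound for $|\zeta_x|$.
\end{proposition}

\begin{proposition}\label{prop:two}
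Let $I\subset(0,1)$ be a compact interval on which $f''>0$. For every $\gamma>0$ there is $e>0$, depending only on $\gamma$, $I$ and the rates, with the following property. Let $a\in I$, and let $Q$ be a square of side $r\le\frac14$ with $2Q\subset(0,T)\times\R$. If
\[
 m(2Q)\le er\qquad\text{and}\qquad \operatorname*{osc}_{2Q}\big(h-ax+f(a)t\big)\le er,
\]
then $\avg_Q\av{|\rho-a|}\le\gamma$.
\end{proposition}

The conclusions of Propositions~\ref{prop:max} and \ref{prop:two}, as well as \eqref{eq:ent}, are invariant under the rescaling $h\mapsto r^{-1}h(t_0+rt,x_0+rx)$, provided that $m$ is rescaled like a length. Adding a constant to $h$ is also harmless.

\section{The limit equation for arbitrary data}\label{sec:weak}

\subsection{Identification of the flux}

We begin with the limits in which the dissipation vanishes.

\begin{lemma}\label{lem:visc}
Let $h_n$ be rescaled copies of limit points, defined on a common open rectangle $O$ whose width before rescaling is at most $\frac12$. Suppose that $h_n\to k$ uniformly and that $m_n(O)\to0$. If $\zeta\in C^1$ and $k-\zeta$ has a local maximum or minimum at a point of $O$, then $\zeta_t+f(\zeta_x)=0$ at that point.
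\end{lemma}

\begin{proof}
We may assume that $k-\zeta$ has a strict maximum, equal to $0$, at $(t_0,x_0)$; minima are treated in the same way. Fix a small $r$, and then $\Delta\ll r$. For $|t-t_0|\le\Delta$, the maximum $M(t)\le0$ of $k-\zeta$ over $|x-x_0|\le r$ is not attained at the endpoints, and the same holds for $h_n-\zeta$ if $n$ is large. We apply Proposition~\ref{prop:max} to $h_n$, let $n\to\infty$, and then let $\theta\to0$.

If $\zeta_t+f(\zeta_x)\ge\gamma>0$ near $(t_0,x_0)$, this gives $M(t_0)-M(t_0-\Delta)\le-\gamma\Delta$. If $\zeta_t+f(\zeta_x)\le-\gamma$, it gives $M(t_0+\Delta)-M(t_0)\ge\gamma\Delta$. Both contradict $M\le0=M(t_0)$.
\end{proof}

At almost every point $z$, the function $h$ is differentiable, and $m(Q)=O(r^2)$ for the squares $Q$ of side $r$ centered at $z$. The rescalings of $h$ at $z$ therefore converge to an affine function, with vanishing dissipation. By Lemma~\ref{lem:visc},
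\begin{equation}\label{eq:hj}
 h_t+f(h_x)=0,\qquad\text{that is,}\qquad\av f=f(u),\qquad\text{almost everywhere.}
\end{equation}
The hypotheses of Proposition~\ref{prop:two} then hold on all small squares centered at $z$, with $a=u(z)$, if $0<u(z)<1$ and $f''(u(z))>0$. Lebesgue's differentiation theorem gives
\begin{equation}\label{eq:dirac}
 \nu_{t,x}=\delta_{u(t,x)}\quad\text{almost everywhere on }\{0<u<1,\ f''(u)>0\}.
\end{equation}
Since $h$ was an arbitrary point in the support of the limit law, \eqref{eq:hj} proves our first result.

\begin{theorem}\label{thm:weak}
Assume {\rm(H1)} and {\rm(H2)}, and let the initial laws be arbitrary. Every limit law of $h^N$ is concentrated on Lipschitz functions that satisfy $h_t+f(h_x)=0$ almost everywhere. In particular, the limiting density $u=h_x$ is almost surely a weak solution of \eqref{eq:cl}.
\end{theorem}

\subsection{Squares with little dissipation}

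From now on we fix $a\in(0,1)$ with $f''(a)>0$, and $\delta>0$ such that $f''>0$ on $[a-\delta,a+\delta]\subset(0,1)$. Constants may depend on $a$ and $\delta$, but never on $T$. The exceptional set is
\[
 E=\{(t,x):|u(t,x)-a|>\delta\}.
\]
We shall use the following known fact \cite{KR}. For Lipschitz initial data, the $x$-derivative of the viscosity solution of $k_t+f(k_x)=0$ is the Kruzhkov solution of \eqref{eq:cl}. By finite speed of propagation, the derivative of any local Lipschitz viscosity solution satisfies the Kruzhkov inequalities.

\begin{lemma}\label{lem:reg}
There is $s_1\in(0,\delta^2)$ with the following property. For every $\gamma>0$ there is $c_\gamma>0$ such that, if $Q$ is a square of side $r\le\frac18$ with $3Q\subset(0,T)\times\R$, then
\[
 \avg_{3Q}(u-a)^2\le s_1\quad\text{and}\quad m(3Q)\le c_\gamma r\qquad\Longrightarrow\qquad|E\cap Q|\le\gamma|Q| .
\]
\end{lemma}

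\begin{proof}
Suppose that the assertion fails for some $\gamma$, with $s_1$ to be fixed below. We rescale the counterexamples so that $Q$ is the unit square. Along a subsequence, $h_n\to k$ uniformly on $3Q$, while $m_n(3Q)\to0$ and $|E_n\cap Q|>\gamma$. The function $U=k_x$ satisfies $\avg_{3Q}(U-a)^2\le s_1$.

By Lemma~\ref{lem:visc}, $k$ is a viscosity solution both forward and backward in time. Hence all Kruzhkov inequalities for $U$ are equalities. Differentiating them with respect to the level, as in \cite{LPT}, we find that for almost every $\xi$,
\[
 \partial_t\mathbf 1_{\{U>\xi\}}+f'(\xi)\,\partial_x\mathbf 1_{\{U>\xi\}}=0\quad\text{in the interior of }3Q .
\]
Choose two such levels $\xi_1\in(a+\frac\delta8,a+\frac\delta4)$ and $\xi_2\in(a+\frac\delta3,a+\frac\delta2)$.

Suppose that $U>a+\frac\delta2$ on a subset of $Q$ of positive measure. Then $U>\xi_2$ along a family, of positive measure, of lines with speed $f'(\xi_2)$ that meet $Q$. By Fubini's theorem, for almost every such line, $U>\xi_1$ along almost every line with speed $f'(\xi_1)$ that crosses it in $2Q$. Since $f'(\xi_2)-f'(\xi_1)\ge c$, the latter lines cover an area at least $c$ in $3Q$. This is impossible if $s_1$ is small enough. The case $U<a-\frac\delta2$ is symmetric, so that $|U-a|\le\frac\delta2$ almost everywhere in $Q$.

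Now fix $\gamma'>0$, and let $e$ be given by Proposition~\ref{prop:two} for $\gamma'$ and $I=[a-\delta,a+\delta]$. The function $k$ is differentiable and solves the equation almost everywhere. By Vitali's theorem, there are finitely many disjoint squares $Q_i\subset Q$ of sides $r_i$, covering all of $Q$ but an area $\gamma'$, and slopes $a_i$ with $|a_i-a|\le\frac\delta2$, such that
\[
 \operatorname*{osc}_{2Q_i}\big(k-a_ix+f(a_i)t\big)\le\tfrac12er_i .
\]
For large $n$, Proposition~\ref{prop:two} applies to $h_n$ on each $Q_i$. It gives $|E_n\cap Q|\le\gamma'+2\gamma'/\delta$, which is a contradiction for small $\gamma'$.
\end{proof}

\section{The global-in-time convergence analysis}\label{sec:main}

In this section we assume (I), with $\varepsilon=\|u_0-a\|_\infty$ smaller than a constant that will be reduced finitely many times. We set
\[
 \delta_1=(s_1/8)^{1/2}\le\delta/2,\qquad s_0=\delta_1^2/4,\qquad J=[a-\delta_1,a+\delta_1].
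\]
For $b\in J$, the relative quantities are
\begin{gather*}
 f(u|b)=f(u)-f(b)-f'(b)(u-b),\qquad S_b=\av S-S(b)-S'(b)(u-b),\\
 q_b=\av q-q(b)-S'(b)\big(f(u)-f(b)\big),\qquad P_b=(u-b)q_b-\big(f(u)-f(b)\big)S_b .
\end{gather*}
All of them are bounded. By \eqref{eq:hj}, $q_b=\av{\int_b^\rho(S'(s)-S'(b))f'(s)\,ds}$. Together with $S''\ge4$, this gives
\begin{equation}\label{eq:crude}
 (u-b)^2+|f(u|b)|+|q_b|+\mathbf 1_E\le CS_b .
\end{equation}
Outside $E$, the measure $\nu_{t,x}$ is a Dirac mass by \eqref{eq:dirac}, so that
\[
 P_b=\frac12\int_b^u\!\!\int_b^u\big(S'(s)-S'(r)\big)\big(f'(s)-f'(r)\big)\,ds\,dr .
\]
Consequently,
\begin{equation}\label{eq:tartar}
 c(u-b)^4\le P_b\le C(u-b)^4,\qquad f(u|b)\ge c(u-b)^2\qquad\text{outside }E .
\end{equation}

Let $b(t,x)\in J$ be a Lipschitz solution of \eqref{eq:cl}. Then $\partial_tS_b+\partial_xq_b=-m-S''(b)b_xf(u|b)$. Hence \eqref{eq:ent} gives
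\begin{equation}\label{eq:rel}
 \int wS_b\,dx\Big|_s^t+\int_{(s,t)\times\R}w\,dm\le\int_s^t\!\!\int\big(w_tS_b+w_xq_b+C|b_x|wS_b\big)
\end{equation}
for almost all $s<t$, and also for $s=0$. Here $w\ge0$ is Lipschitz, and either has compact support or decays exponentially in $x$ together with its gradient.

Take $b=a$ in \eqref{eq:rel}. A cutoff that shrinks at a sufficiently large speed shows that the integral of $(u-a)^2(t,\cdot)$ over an interval of length $r$ is at most $C\varepsilon^2(r+t)$. By periodicity, its integral over a period is at most $C\varepsilon^2$. Thus, for a square $Q\subset[0,T]\times\R$ of side $r$,
\begin{equation}\label{eq:init}
 \avg_Q(u-a)^2\le C\varepsilon^2\le s_0\qquad\text{if }r\ge\tfrac18\ \text{ or }\ Q\subset\{t\le11r\}.
\end{equation}

We now make an \textit{a~priori} assumption at a length scale $\lambda\in(0,\frac18]$:
\begin{equation}\label{eq:apriori}
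 \avg_Q(u-a)^2\le s_0\quad\text{for every square }Q\subset[0,T]\times\R\text{ of side at least }\lambda .
\end{equation}
It holds for $\lambda=\frac18$ by \eqref{eq:init}, and it will be recovered with $\lambda/2$ in place of $\lambda$. Until then, \emph{we rescale so that $\lambda=1$}, and keep the same notation. The period becomes $1/\lambda$, and no constant below depends on it. Summing \eqref{eq:apriori} over unit squares and using $|h_t|\le C$, we obtain the rough bound
\begin{equation}\label{eq:rough}
 |h(t,x)-h(t,y)-a(x-y)|\le\tfrac12\delta_1|x-y|+C .
\end{equation}

\subsection{A preliminary estimate for the exceptional set}

The following lemma charges $E$ partly to the dissipation and partly to the quartic term in \eqref{eq:tartar}.

\begin{lemma}\label{lem:cover}
For every $\gamma>0$ there is $K_\gamma$ with the following property. Let $0\le s<t\le T$ and $\Omega=(s,t)\times\R$. Let $b:\Omega\to J$ be measurable, and let $w>0$ satisfy $|\nabla\log w|\le1$ on $\Omega$. Then
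\[
 \iint_{\Omega\cap E}w\le\gamma\iint_{\Omega\setminus E}w(u-b)^4+K_\gamma\int_\Omega w\,dm+C\iint_{\Omega'}wS_b .
\]
Here $\Omega'$ is the part of $\Omega$ within distance $10$ of the times $s$ and $t$. If $s=0$, the layer at time $s$ can be omitted.
\end{lemma}

\begin{proof}
On $\Omega'$ we use $\mathbf 1_E\le CS_b$. Let $z=(t_z,x_z)\in E\cap(\Omega\setminus\Omega')$ be a Lebesgue point of $u$, and consider the average of $(u-a)^2$ over the square of side $r$ centered at $z$. It exceeds $s_1$ for small $r$. It is at most $s_0$ for $r=\min(1,t_z/10)$, by \eqref{eq:apriori} and \eqref{eq:init}. Let $r_z$ be the largest side below this value for which the average equals $s_1$, and let $Q_z$ be the corresponding square. Then $3Q_z\subset\Omega$. Moreover, $\avg_{3Q_z}(u-a)^2\le s_1$, by maximality, by \eqref{eq:apriori} or by \eqref{eq:init}. The weight $w$ varies by a bounded factor on $3Q_z$.

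Fix $\gamma'\le s_1/2$. Let $E_1$ be the set of these points with $m(3Q_z)>c_{\gamma'}r_z$, and let $E_2$ be the set of the others. For $z\in E_1$, since $r_z\le1$,
\[
 \iint_{3Q_z}w\le Cc_{\gamma'}^{-1}\int_{3Q_z}w\,dm .
\]
For $z\in E_2$, Lemma~\ref{lem:reg} gives $|E\cap Q_z|\le\gamma'|Q_z|$. It follows that $\avg_{Q_z}(u-a)^2\mathbf 1_{E^c}\ge s_1/2$. Since $(b-a)^2\le s_1/8$, we obtain $\avg_{Q_z}(u-b)^2\mathbf 1_{E^c}\ge s_1/8$. By the Cauchy--Schwarz inequality,
\[
 \iint_{Q_z\cap E}w\le C\gamma'\iint_{Q_z\setminus E}w(u-b)^4 .
\]
Besicovitch's theorem provides a cover of $E_1$ by squares $3Q_z$, and a cover of $E_2$ by squares $Q_z$, both with bounded overlap. We sum over these covers and choose $\gamma'$ with $C\gamma'\le\gamma$.
\end{proof}

\subsection{A preliminary estimate for the height function}

We compare $h$ with the Hopf--Lax formula for the flux restricted to $J$. Set
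\[
 G(v)=\max_{b\in J}\big(bv-f(b)\big),\qquad\HL_t\phi(x)=\inf_y\Big[\phi(y)+tG\Big(\frac{x-y}t\Big)\Big].
\]
The derivative $G'$ is Lipschitz and takes values in $J$. Moreover,
\begin{equation}\label{eq:G}
 \big|tG(z/t)-az-\delta_1|z|\big|\le Ct,\qquad\big|(t+1)G\big(z/(t+1)\big)-tG(z/t)\big|\le C .
\end{equation}

\begin{proposition}\label{prop:compare}
Under the assumption \eqref{eq:apriori}, for all $0\le s<t\le T$,
\begin{equation}\label{eq:compare}
 \|h(t)-\HL_{t-s}h(s)\|_\infty\le C\log(2+t-s).
\end{equation}
\end{proposition}

\begin{proof}
By continuity, it suffices to consider almost every $s$. We fix $x_0\in\R$ and, for $s\le r\le t$, introduce the two barriers
\begin{align*}
 \zeta^+(r,x)&=h(s,x_0)+(1+r-s)\,G\Big(\frac{x-x_0}{1+r-s}\Big),\\
 \zeta^-(r,x)&=\HL_{t-s}h(s)(x_0)-(1+t-r)\,G\Big(\frac{x_0-x}{1+t-r}\Big).
\end{align*}
For $\sigma=\pm1$, the function $\zeta=\zeta^\sigma$ is a $C^{1,1}$ solution of $\zeta_r+f(\zeta_x)=0$. Its slope $b=\zeta_x$ lies in $J$, and
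\begin{equation}\label{eq:bx}
 \int_s^t\|b_x(r)\|_\infty\,dr\le C\log(2+t-s).
\end{equation}
For a small constant $\theta$ to be chosen, we set
\[
 w=e^{\sigma\theta(h-\zeta)},\qquad X(r)=\int wS_b\,dx,\qquad Y(r)=\int w\,dx .
\]
By \eqref{eq:rough} and \eqref{eq:G}, $w$ decays exponentially in $x$. At time $s$ we have $\sigma(h-\zeta)\le C$. For $\sigma=1$ this follows from \eqref{eq:rough}, and for $\sigma=-1$ from the definition of $\HL_{t-s}$. In both cases we also have $\sigma(h-\zeta)\le C(1+t-s)-\frac12\delta_1|x-x_0|$ at time $s$. Therefore
\begin{equation}\label{eq:Ys}
 X(s)+Y(s)\le C\theta^{-1}(1+t-s).
\end{equation}

By \eqref{eq:hj}, $w_r=-\sigma\theta w(f(u)-f(b))$ and $w_x=\sigma\theta w(u-b)$. Thus
\begin{equation}\label{eq:XY}
 w_rS_b+w_xq_b=\sigma\theta wP_b,\qquad Y'=\int w\big(-\sigma\theta f(u|b)+f''(b)b_x\big)\,dx .
\end{equation}
Let $Z=X+\kappa Y$, with $\kappa$ chosen as follows. If $\sigma=-1$, we take $\kappa=(1+t-s)^{-1}$. The term with $P_b$ then has a good sign outside $E$, and $\kappa\theta\int w|f(u|b)|\le C\kappa Z$. If $\sigma=1$, we take for $\kappa$ a large constant, so that $P_b-\kappa f(u|b)\le-(u-b)^4$ outside $E$, by \eqref{eq:tartar}.

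In both cases, \eqref{eq:rel} and \eqref{eq:XY} give, for almost every $r$ and with $\Omega=(s,r)\times\R$,
\[
 Z(r)+\int_\Omega w\,dm+c\theta\iint_{\Omega\setminus E}w(u-b)^4\le Z(s)+\int_s^r\omega Z+C_1\theta\iint_{\Omega\cap E}w .
\]
Here $\omega=C\|b_x\|_\infty+C(1+t-s)^{-1}$, and $c$, $C$, $C_1$ are independent of $\theta$.

We apply Lemma~\ref{lem:cover} with $\gamma=c/C_1$. We take $\theta$ so small that $|\nabla\log w|\le1$ and $C_1\theta K_\gamma\le1$. The first two terms from the lemma are then absorbed by the left-hand side. Let $Z^*(r)$ be the essential supremum of $Z$ on $(s,r)$. The layer term is at most $C\theta Z^*(r)$, which is at most $\frac12Z^*(r)$ for small $\theta$. Therefore
\[
 Z^*(r)\le2Z(s)+2\int_s^r\omega Z^* .
\]
Gronwall's inequality, \eqref{eq:bx} and \eqref{eq:Ys} yield $Y(t)\le C(2+t-s)^C$. Since $\log w$ is Lipschitz in $x$, we conclude that
\[
 \sigma(h-\zeta^\sigma)(t,x)\le C\log(2+t-s)\qquad\text{for all }x .
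\]
For $\sigma=1$, minimizing over $x_0$ gives the upper bound in \eqref{eq:compare}. For $\sigma=-1$, the choice $x=x_0$ gives the lower bound.
\end{proof}

\subsection{A refined estimate for the slope}

The bound \eqref{eq:rough} is too weak to recover \eqref{eq:apriori}. We improve it by means of the regularizing effect of $\HL_t$.

\begin{lemma}\label{lem:HL}
Suppose that $|\phi(x)-\phi(y)-a(x-y)|\le\beta|x-y|+B$ for all $x,y$, where $\phi$ is Lipschitz and $\beta\le\delta_1/2$. Then $|\partial_x\HL_t\phi-a|\le\beta+C(B/t)^{1/2}$ almost everywhere.
\end{lemma}

\begin{proof}
At a point $x$ of differentiability, let $y=x-tv$ be a minimizer. The derivative is $p=G'(v)$. Suppose that $p>p_0:=a+\beta$, so that $v\ge f'(p)>v_0:=f'(p_0)$. A comparison with the competitor $y_0=x-tv_0$ gives
\[
 t\big(G(v)-G(v_0)\big)\le\phi(y_0)-\phi(y)\le p_0t(v-v_0)+B .
\]
On the other hand,
\[
 G(v)-G(v_0)-p_0(v-v_0)=(p-p_0)v-f(p)+f(p_0)\ge c(p-p_0)^2 .
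\]
This proves the upper bound, and the lower bound is symmetric.
\end{proof}

We claim that there is a constant $B_0$ such that, for every $B\ge B_0$,
\begin{equation}\label{eq:fine}
 |h(t,x)-h(t,y)-a(x-y)|\le(\varepsilon+B^{-2})|x-y|+B\qquad\text{for all }t,x,y .
\end{equation}
This is true if $B$ exceeds the period, because the mean density is conserved and lies within $\varepsilon$ of $a$. It therefore suffices to deduce \eqref{eq:fine} for $B$ from \eqref{eq:fine} for $2B$.

Let $s=\max(t-B^6,0)$. If $s>0$, Lemma~\ref{lem:HL} shows that the slope of $\HL_{t-s}h(s)$ differs from $a$ by at most
\[
 \varepsilon+(2B)^{-2}+CB^{-5/2}\le\varepsilon+B^{-2}.
\]
If $s=0$, it differs from $a$ by at most $\varepsilon$. By \eqref{eq:compare}, $h(t)$ is within $C\log(2+B^6)\le B/2$ of $\HL_{t-s}h(s)$. This proves the claim.

\subsection{Justification of the \textit{a~priori} assumption \eqref{eq:apriori}}

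Let $B\ge B_0$ be a large constant to be chosen. We set $\theta=B^{-1}$ and $\beta=2B^{-2}$, and assume that $\varepsilon\le B^{-2}$. Fix a point $(t_0,x_0)$ and, for $0\le t\le t_0$, define
\begin{align*}
 k(t,x)&=h(t,x)-h(t_0,x_0)-a(x-x_0)+f(a)(t-t_0),\\
 \xi&=x-x_0-f'(a)(t-t_0).
\end{align*}
Since $G(f'(a))=af'(a)-f(a)$, the upper bound in \eqref{eq:compare} shows that, on the line $\xi=0$,
\[
 k\ge-C\log(2+t_0-t)\ge-\beta^2(t_0-t)-B,
\]
if $B$ is large. With \eqref{eq:fine}, this gives $k\ge-\beta|\xi|-\beta^2(t_0-t)-2B$ everywhere. The weight
\[
 w=\exp\big(-\theta\,[\,k+2\beta|\xi|+2\beta^2(t_0-t)\,]\big)
\]
therefore satisfies
\begin{equation}\label{eq:wint}
 \int w(0,x)\,dx\le\frac C{\theta\beta},\qquad\int_0^{t_0}\!\!\int w\le\frac C{\theta^2\beta^3}.
\end{equation}

A direct calculation gives
\[
 w_tS_a+w_xq_a=\theta w\Big(-P_a-2\beta\operatorname{sgn}(\xi)\big(q_a-f'(a)S_a\big)+2\beta^2S_a\Big).
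\]
Outside $E$ we have $|q_a-f'(a)S_a|\le C|u-a|^3$ and $S_a\le C(u-a)^2$. By \eqref{eq:tartar} and Young's inequality,
\[
 w_tS_a+w_xq_a\le\theta w\big(-c(u-a)^4\mathbf 1_{E^c}+C\beta^4+C_1\mathbf 1_E\big).
\]
We insert this into \eqref{eq:rel}, with $b=a$ and $s=0$. For $B$ large, the term with $\mathbf 1_E$ is absorbed by Lemma~\ref{lem:cover}, exactly as in the proof of Proposition~\ref{prop:compare}. Using $S_a\le C\varepsilon^2$ at time $0$ and \eqref{eq:wint}, we arrive at
\[
 \operatorname*{ess\,sup}_{0<t<t_0}\int wS_a\,dx\le\frac{C\varepsilon^2}{\theta\beta}+\frac{C\theta\beta^4}{\theta^2\beta^3}\le\frac{C\beta}\theta\le\frac CB ,
\]
where $C$ is independent of $B$.

Let $Q\subset[0,T]\times\R$ be a square with side in $[\frac12,1]$, and let $(t_0,x_0)$ be the midpoint of its top edge. Then $w\ge c$ on $Q$, so that $\avg_Q(u-a)^2\le C/B$. We now fix $B$ so large that $C/B\le s_0$. This recovers \eqref{eq:apriori} at half the scale.

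The resulting restriction on $\varepsilon$ is independent of $\lambda$ and $T$. By induction, \eqref{eq:apriori} holds for $\lambda=2^{-n}$ for all $n\ge3$. In the original variables, \eqref{eq:compare} reads
\[
 \|h(t)-\HL_th(0)\|_\infty\le C\lambda\log(2+t/\lambda).
\]
Letting $\lambda\to0$, we obtain $h(t)=\HL_th(0)$, where $h(0,x)=\int_0^xu_0$. The slopes of $h(0)$ lie in the interior of $J$, where $f$ is convex. Hence this is the Hopf--Lax formula for the viscosity solution \cite{Ev}, and $h_x$ is the Kruzhkov solution.

The limit point is therefore unique, and the whole sequence $h^N$ converges to it in probability under the original law. The case $f''(a)<0$ follows from the reflection $x\mapsto-x$, which preserves the hypotheses and replaces $f$ by $-f$. A summation by parts gives the main result of this article.

\begin{theorem}\label{thm:main}
Assume {\rm(H1)} and {\rm(H2)}, and let $a\in(0,1)$ satisfy $f''(a)\neq0$. There is $\varepsilon_0>0$, depending only on the rates and on $a$, with the following property. Let the initial law satisfy {\rm(I)} with $\|u_0-a\|_\infty\le\varepsilon_0$, and let $u$ be the Kruzhkov solution of \eqref{eq:cl} with initial data $u_0$. Then, for every $T>0$ and every continuous $1$-periodic function $\varphi$,
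\[
 \sup_{0\le t\le T}\Big|\frac1N\sum_{x\in\T_N}\varphi\Big(\frac xN\Big)\eta_x(t)-\int_0^1\varphi(x)u(t,x)\,dx\Big|\longrightarrow0
\]
in probability, as $N\to\infty$.
\end{theorem}

\begin{remark}
The profile $u_0$ is only measurable, and its amplitude does not tend to zero with $N$. The theorem thus covers the formation, interaction and decay of arbitrarily many shocks. Nothing is assumed about $f$ away from the density $a$.
\end{remark}

\begin{remark}
The choice $\theta=(m(Q)/\Delta)^{1/3}$ in Proposition~\ref{prop:max} shows that the height violates the viscosity condition by at most a constant times the cube root of the local dissipation rate, when this rate is small. This bound takes the place of the comparison principle that is available for monotone systems.
\end{remark}

\section{Concluding remarks}\label{sec:conclusion}

The Euler limit has been analyzed for finite-range exclusion processes with Bernoulli invariant measures, without monotonicity, artificial viscosity or convexity of the flux. An estimate for the current at a smoothed extremum of the height shows that all limit points are weak solutions. Near a density with $f''\ne0$, an induction on the length scale excludes large excursions and identifies the limit as the Kruzhkov solution, for any final time.

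We have not determined the limit for large data, or for data near an inflection point of the flux. In those regimes one entropy inequality allows non-classical shocks, and the selection may depend on the rates and not only on $f$. Invariant measures that are not of product form, and higher dimensions, are not treated here.

\appendix

\section{Proof of Proposition~\ref{prop:entropy}}\label{app:A}

\emph{Step 1: the entropy balance.}
Under the conditioned law, the exchange $(x,x+z)$ has a predictable rate $Nc_z(\tau_x\eta)v_{x,z}(t)$. The relative entropy of this law with respect to the original one is at most $\log\log N$. By Girsanov's formula,
\[
 K(t):=\E\sum_{x,z}c_z(\tau_x\eta)\big(v_{x,z}\log v_{x,z}-v_{x,z}+1\big)\quad\text{satisfies}\quad\int_0^TK\,dt\to0 .
\]
Let $\Ent_\Lambda=\int g_\Lambda\log g_\Lambda\,d\pi$. We use the inequality $vs\le\alpha^{-1}(v\log v-v+e^{\alpha s})$, with an exponent $\alpha_x\in(0,1)$ for each $x$. It gives, in the sense of distributions,
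\begin{equation}\label{eq:A1}
 \frac1N\frac d{dt}\Ent_\Lambda\le\sum_{x,z}\frac1{\alpha_x}\E\Big[c_z(\tau_x\eta)\Big(\Big(\frac{g_\Lambda(\eta^{x,x+z})}{g_\Lambda(\eta)}\Big)^{\alpha_x}-1\Big)\Big]+\frac K{\min_x\alpha_x}.
\end{equation}
Zeros of $g_\Lambda$ are handled by replacing $g_\Lambda$ with $g_\Lambda+\epsilon$ and letting $\epsilon\to0$.

Set $\Xi=\sum_z(c_z(\eta^{0,z})-c_z(\eta))$. Hypothesis (H2) states that $\sum_x\tau_x\Xi=0$. Expanding $\Xi$ in monomials, we find a local function $\Gamma$ with $\Xi=\Gamma-\tau_1\Gamma$.

For $\Lambda=[y_1,y_2]$ and $y_1+R\le x\le y_2-R$, we take $\alpha_x=\frac12$. With $g=g_\Lambda(\eta)$ and $g'=g_\Lambda(\eta^{x,x+z})$, the corresponding term in \eqref{eq:A1} equals
\[
 \int c_z(\tau_x\eta)(g'-g)\,d\pi-\int c_z(\tau_x\eta)\big(\sqrt{g'}-\sqrt g\big)^2d\pi .
\]
The first integrals add up to $\E\,\tau_{y_1+R}\Gamma-\E\,\tau_{y_2-R+1}\Gamma$. By (H1) and convexity, the second ones add up to at least $c\D_{\Lambda'}$ for any interval $\Lambda'\subset[y_1+R,y_2-R]$. The same calculation for $\Lambda=\T_N$ has no boundary terms, and gives
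\begin{equation}\label{eq:A2}
 \int_0^T\D_{\T_N}\,dt\le C .
\end{equation}

\emph{Step 2: the measures $\nu_{t,x}$.}
Along a subsequence, the laws of $\tau_{\lfloor Nx\rfloor}\eta(t)$ converge, weakly in $(t,x)$, to a measurable family of laws on $\{0,1\}^{\mathbb Z}$. For $|F|\le1$, the Cauchy--Schwarz inequality bounds $|\E[F(\eta^{y,y+1})-F(\eta)]|$ by twice the square root of the $y$-th term of $\D_{\T_N}$. By \eqref{eq:A2},
\begin{equation}\label{eq:A3}
 \frac1N\sum_y\int_0^T\sup_{|F|\le1}\big|\E[F(\eta^{y,y+1})-F(\eta)]\big|\,dt\le CN^{-1/2}.
\end{equation}
The limiting laws are therefore exchangeable. By de Finetti's theorem they have the form $\int\pi_\rho\,d\nu_{t,x}(\rho)$. This gives the convergence in (a), and $h_x=\av\rho$. The identity $h_t=-\av f$ follows from $\mathcal LH(y)=-\tau_yj$ and \eqref{eq:mart}.

\emph{Step 3: the entropy density.}
Divide $\Lambda$ into blocks of $\ell$ sites, with empirical densities $\rho_i$; the remaining sites contribute $O(\ell)$. The entropy $\Ent_\Lambda$ is the sum of two terms. The first is the relative entropy of the law of $(\rho_i)_i$. By Stirling's formula, and since each $\rho_i$ takes $\ell+1$ values, it equals $\ell\sum_i\E S(\rho_i)+O(N\ell^{-1}\log\ell)$. The second is the conditional relative entropy given $(\rho_i)_i$. It lies between $0$ and $C(\ell)\D_\Lambda$, by the logarithmic Sobolev inequality for a finite irreducible chain and its tensorization.

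We average over the position of the blocks, use \eqref{eq:A2} and Step 2, and let $N\to\infty$ and then $\ell\to\infty$. For continuous $\psi$, this yields
\begin{equation}\label{eq:A4}
 \frac1N\int_0^T\psi(t)\Ent_{[Nx_1,Nx_2]}\,dt\to\int_0^T\!\!\int_{x_1}^{x_2}\psi\av S .
\end{equation}
Under (I), the conditioned initial law has relative entropy at most $\log\log N$ with respect to the original product law. Together with \eqref{eq:mart}, this gives $N^{-1}\Ent_{[Nx_1,Nx_2]}(0)\to\int_{x_1}^{x_2}S(u_0)$.

\emph{Step 4: the boundary terms.}
For the remaining terms in \eqref{eq:A1} we take $\alpha_x=\alpha$. Those near $y_2$ involve only the window $W=[y_2-2R,y_2+2R]$. Let $\varpi$ be the conditional law of $\eta|_W$ given $\eta|_{\Lambda\setminus W}$, and let $\varpi_0$ be its marginal on $W\cap\Lambda$. These terms add up to $\E\,\Phi_\alpha(\varpi)$, where
\[
 \Phi_\alpha(\varpi)=\frac1\alpha\sum_{y_2-R<x\le y_2}\sum_z\sum_{\eta|_W}\varpi(\eta)c_z(\tau_x\eta)\Big(\Big(\frac{\varpi_0(\eta^{x,x+z})}{\varpi_0(\eta)}\Big)^\alpha-1\Big).
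\]
The function $\Phi_\alpha$ is continuous, because $\varpi\le\varpi_0$ and $\alpha<1$.

Let $\hat\rho$ be the empirical density of the $\ell$ sites immediately to the left of $W$. We claim that $\E\|\varpi-\pi_{\hat\rho}\|$, averaged over $t$ and $y_2$, tends to zero as $N\to\infty$ and then $\ell\to\infty$. Indeed, let $F$ be a function of $\eta|_W$, and let $F_0$ be a function of $\eta|_{\Lambda\setminus W}$, both bounded by one. Exchanges outside $\Lambda\setminus W$ leave $F_0$ unchanged. By \eqref{eq:A3}, we may therefore replace $F$ in $\E[F_0F]$ by the mean $F^\ell$ of $\ell$ disjoint translates of $F$ to the right, at a vanishing average cost. By Step 2, the average of $\E|F^\ell-\bar F(\hat\rho)|$ has a limit of order $\ell^{-1/2}$. The claim follows by taking $F_0=\operatorname{sgn}(\varpi(F)-\bar F(\hat\rho))$.

Thus $\E\,\Phi_\alpha(\varpi)$ converges weakly in $(t,y_2/N)$ to $\av{\Phi_\alpha(\pi_\rho)}$. Let $f_\pm(\rho)\le C\rho(1-\rho)$ be the equilibrium rates at which a bond is crossed to the right and to the left, so that $f=f_+-f_-$. Then
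\[
 \Phi_\alpha(\pi_\rho)=\alpha^{-1}\big[f_+\,(e^{-\alpha S'(\rho)}-1)+f_-\,(e^{\alpha S'(\rho)}-1)\big]\longrightarrow-S'(\rho)f(\rho),
\]
uniformly in $\rho$ as $\alpha\to0$. The left endpoint gives $+S'f$ in the same way. Together with Step 1, this identifies the entropy flux as $S'f+\bar\Gamma$.

This function equals $q$ up to a constant. To see this, let $A=\sum_{|y|\le n}y\,\eta_y$ with $n$ large, and take covariances under $\pi_\rho$. A change of variables in the definition of $\Xi$ gives $\operatorname{Cov}(\Xi,A)=f(\rho)$. On the other hand, $\Xi=\Gamma-\tau_1\Gamma$ gives
\[
 \operatorname{Cov}(\Xi,A)=-\sum_y\operatorname{Cov}(\Gamma,\eta_y)=-\rho(1-\rho)\bar\Gamma'(\rho).
\]
Hence $\bar\Gamma'=-S''f$, and $(S'f+\bar\Gamma)'=S'f'$.

\emph{Step 5: conclusion.}
We average \eqref{eq:A1} over $\Lambda=[Nx_1',Nx_2']$, where $x_1'$ and $x_2'$ have smooth probability densities $a_1$ and $a_2$. Their supports lie to the left and to the right of $[x_1,x_2]$, within an interval of length less than one. Let $\chi$ be the compactly supported function with $\chi'=a_1-a_2$. For smooth $\psi\ge0$ with compact support in $(0,T)$, Steps 1--4 give
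\begin{equation}\label{eq:A5}
 c\limsup_{N\to\infty}\int\psi\,\D_{[Nx_1,Nx_2]}\,dt\le\iint\big(\psi'\chi\av S+\psi\chi'\av q\big).
\end{equation}
Products $\psi\chi$ of this type, suitably normalized, form an approximate identity. Hence $m\ge0$. Letting $\psi\chi$ decrease to $\mathbf 1_Q$ gives \eqref{eq:Dm}, and \eqref{eq:ent} follows by cutting off in time.

Under (I), we may allow $\psi(0)\ne0$ in \eqref{eq:A5}, at the price of the additional term $\psi(0)\int\chi S(u_0)$ on the right-hand side. Extend $\av S$ and $\av q$ by zero to negative times. The same approximation argument shows that $-\partial_t\av S-\partial_x\av q+\delta_{t=0}\,S(u_0)\ge0$ on $(-\infty,T)\times\R$. This gives the case $s=0$, and completes the proof.

\section{Proofs of Propositions~\ref{prop:max} and \ref{prop:two}}\label{app:B}

Both proofs rest on the following estimate, which holds for an arbitrary law of $\eta$.

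\begin{lemma}\label{lem:soft}
Let $\theta\in(0,1)$ and $\sigma=\pm1$, and let $\Lambda=[y_1,y_2]$ contain at least $1/\theta$ sites. Let $b_y$ be real numbers with $|b_y|\le C_0$ and $|b_{y+1}-b_y|\le\kappa$. Define the probability vector $(p_y(\eta))_{y\in\Lambda}$ by $p_y/p_{y-1}=e^{\sigma\theta(\eta_y-b_y)}$. Then, for every local function $F$,
\[
 \Big|\E\sum_{y\in\Lambda}p_y\big(\tau_yF-\bar F(b_y)\big)\Big|\le C\mathcal E,\qquad
 \mathcal E=\theta+\frac\kappa\theta+\Big(\frac{\D_\Lambda}\theta\Big)^{1/2}+\frac{\E(p_{y_1}+p_{y_2})}\theta,
\]
where $C$ depends only on $F$ and $C_0$.
\end{lemma}

\begin{proof}
Since $\log p_y$ is $C\theta$-Lipschitz in $y$, we have $p_y\le C\theta$. Write $[F]_k=\E\sum_yp_yb_y^k\,\tau_yF$. The terms with $y$ at a bounded distance from the endpoints contribute $O(\theta\mathcal E)$, and will be ignored.

Fix $i\in\mathbb Z$. Let a prime denote evaluation after the exchange at the bond $(y+i,y+i+1)$, and let $g=g_\Lambda$. Then
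\[
 \E\big[p_y((\tau_yF)'-\tau_yF)\big]=\int\tau_yF\,p_y(g'-g)\,d\pi+\int\tau_yF\,g'(p_y'-p_y)\,d\pi .
\]
By the Cauchy--Schwarz inequality, $\sum_yp_y=1$ and $p_y\le C\theta$, the first integrals sum over $y$ to $O((\theta\D_\Lambda)^{1/2})$. Before normalization, the exchange modifies only the weight of the site $y+i$, and by a factor $e^{\pm\theta}$. Hence $|p_y'-p_y|\le C\theta p_{y+i}p_y\le C\theta^2p_y$ if $i\neq0$, while $|p_y'-p_y|\le C\theta p_y$ if $i=0$. We conclude that
\begin{equation}\label{eq:B1}
 \big[F(\eta^{i,i+1})-F(\eta)\big]_k=
 \begin{cases}O(\theta\mathcal E),&i\ne0,\\ O(\mathcal E),&i=0.\end{cases}
\end{equation}

Next, we shift the index $y$ by one in the definition of $[F]_k$. Since $p_{y+1}=p_y\big(1+\sigma\theta(\eta_{y+1}-b_{y+1})+O(\theta^2)\big)$, we obtain
\begin{equation}\label{eq:B2}
 \sigma\theta\big([\eta_1\,\tau_1F]_k-[\tau_1F]_{k+1}\big)=[F-\tau_1F]_k+O(\theta\mathcal E).
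\end{equation}
Let $F_n=\eta_1\cdots\eta_n$, with $F_0=1$, and take $F=F_{n-1}$. Then $\eta_1\tau_1F=F_n$, and $\tau_1F$ is obtained from $F$ by exchanges with $i\ge1$. Thus \eqref{eq:B1} and \eqref{eq:B2} give $[F_n]_k=[F_{n-1}]_{k+1}+O(\mathcal E)$. By induction, $[F_n]_0=[1]_n+O(\mathcal E)$.

Every monomial of degree $n$ is obtained from $F_n$ by finitely many exchanges, and its mean under $\pi_\rho$ is $\rho^n$. The lemma follows from \eqref{eq:B1} by linearity.
\end{proof}

Let $\Psi(t,y)$ be deterministic, with increments $b_y=\Psi(t,y)-\Psi(t,y-1)$. For $|\Lambda|\le N/2+1$, consider the smoothed extremum
\[
 W=\frac1{\sigma\theta}\log\sum_{y\in\Lambda}e^{\sigma\theta(H(t,y)-\Psi(t,y))}.
\]
Its derivatives with respect to the heights are the weights $p_y$ of Lemma~\ref{lem:soft}. An exchange $(x,x+z)$ changes $W$ by $\pm(1+O(\theta))\sum_{x\le y<x+z}p_y$. Therefore $\mathcal LW=-\sum_yp_y\tau_yj+O(\theta)$, and the martingale part of $W/N$ has variance $O(1/N)$ under the original law. By \eqref{eq:mart} and Lemma~\ref{lem:soft},
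\begin{equation}\label{eq:B3}
 \frac{\E W}N\Big|_{t_1}^{t_2}=-\int_{t_1}^{t_2}\E\sum_yp_y\Big(\frac{\partial_t\Psi}N+f(b_y)\Big)dt+O\Big(\int_{t_1}^{t_2}\mathcal E\,dt\Big)+o(1).
\end{equation}

\begin{proof}[Proof of Proposition~\ref{prop:max}]
Take $\Lambda=[Nx_1,Nx_2]$ and $\Psi(t,y)=N\zeta(t,y/N)$, with $\sigma=1$ for the maximum and $\sigma=-1$ for the minimum. For fixed $\theta$, we have $W/N\to M(t)$ and $\kappa\to0$. The weights at the endpoints are exponentially small, since the extremum is not attained there. By \eqref{eq:Dm},
\[
 \limsup_{N\to\infty}\int_{t_1}^{t_2}\mathcal E\,dt\le\theta\Delta+C\big(\Delta\,m(Q)/\theta\big)^{1/2}.
\]
Up to $o(1)$, the first integral in \eqref{eq:B3} is $\Delta$ times an average of $\zeta_t+f(\zeta_x)$ over $Q$. This gives the assertion.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:two}]
Choose $d>0$ such that $f''\ge c$ on $I+[-d,d]$. Constants may depend on $I$. Let $n$ and $\ell=\vartheta n$ be large integers, independent of $N$, with $\vartheta<1$. Define
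\[
 b(z)=a+d\max\big(-1,\min(z/n,1)\big),\qquad\psi(0)=0,\qquad\psi(z)-\psi(z-1)=b(z).
\]
Let $\Lambda$ and $\Lambda'$ be the lattice intervals corresponding to $2Q$ and $Q$. For $x\in\Lambda'$, let $W_x$ and $p_{x,y}$ be the smoothed maximum and the weights for $\sigma=1$ and $\Psi(y)=\psi(y-x)$.

We have $\psi(z)-az\ge d(|z|-2n)$. If $e<d/4$, the hypothesis on the oscillation shows that the weights at the endpoints are exponentially small, and that $W_x=H(t,x)+O(erN)+o(N)$. In addition,
\[
 W_{x+1}-W_x=\frac1\theta\log\sum_yp_{x,y}e^{\theta b(y-x)}=\sum_yp_{x,y}b(y-x)+O(\theta).
\]

Let $\mathbb A$ denote the expectation averaged over $x\in\Lambda'$ and over the time interval of $Q$, and let
\[
 \omega=e+\theta+(n\theta)^{-1}+(e/\theta)^{1/2}.
\]
We sum the last identity over $x$, and we average \eqref{eq:B3} over $x$, using \eqref{eq:Dm}. For large $N$, this gives
\[
 \mathbb A\sum_yp_{x,y}b(y-x)=a+O(\omega),\qquad\mathbb A\sum_yp_{x,y}f\big(b(y-x)\big)=f(a)+O(\omega).
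\]
By the uniform convexity of $f$ on the range of $b$,
\[
 \mathbb A\sum_yp_{x,y}\min\big(|y-x|/n,1\big)^2\le C\omega .
\]

Call $x$ good if the sites with $|y-x|\le\vartheta\ell$ carry at least half of the weight $p_{x,\cdot}$. By the last bound, the averaged probability that $x$ is not good is at most $C\omega\vartheta^{-4}$. If $x$ is good, one of these sites satisfies $p_{x,y}\ge(6n)^{-1}\ge(6n)^{-1}p_{x,x+\ell}$. Hence
\begin{align*}
 H(x+\ell)-\psi(\ell)&\le H(y)-\psi(y-x)+\theta^{-1}\log(6n)\\
 &\le H(x)+C\vartheta\ell+\theta^{-1}\log(6n).
\end{align*}
Since $\psi(\ell)\le(a+d\vartheta)\ell$, the block density $\hat\rho_x=\ell^{-1}(H(x+\ell)-H(x))$ satisfies
\[
 \mathbb A(\hat\rho_x-a)_+\le C\vartheta+\frac{\log(6n)}{\theta\vartheta n}+\frac{C\omega}{\vartheta^4}.
\]

By Proposition~\ref{prop:entropy}(a) and Jensen's inequality, the same bound holds for $\avg_Q\av{(\rho-a)_+}$. Moreover, $\avg_Q\av{\rho-a}=\avg_Q(h_x-a)=O(e)$. It remains to choose first $\vartheta$ small, then $\theta$ small, then $n$ large, and finally $e$ small.
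\end{proof}

\begin{thebibliography}{99}

\bibitem{AL} M. Avellaneda and F.-H. Lin, \emph{Compactness methods in the theory of homogenization}, Comm. Pure Appl. Math. \textbf{40} (1987), 803--847.

\bibitem{BGRS} C. Bahadoran, H. Guiol, K. Ravishankar, and E. Saada, \emph{Euler hydrodynamics of one-dimensional attractive particle systems}, Ann. Probab. \textbf{34} (2006), 1339--1369.

\bibitem{CC} G. Cao and G.-Q. G. Chen, \emph{Minimal entropy conditions for scalar conservation laws with general convex fluxes}, Quart. Appl. Math. \textbf{81} (2023); arXiv:2212.11430.

\bibitem{DOW} C. De Lellis, F. Otto, and M. Westdickenberg, \emph{Minimal entropy conditions for Burgers equation}, Quart. Appl. Math. \textbf{62} (2004), 687--700.

\bibitem{Ev10} L. C. Evans, \emph{Adjoint and compensated compactness methods for Hamilton--Jacobi PDE}, Arch. Ration. Mech. Anal. \textbf{197} (2010), 1053--1088.

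\bibitem{Ev} L. C. Evans, \emph{Partial differential equations}, 2nd ed., Amer. Math. Soc., Providence, RI, 2010.

\bibitem{FN} J. Fritz and K. Nagy, \emph{On uniqueness of the Euler limit of one-component lattice gas models}, ALEA Lat. Am. J. Probab. Math. Stat. \textbf{1} (2006), 367--392.

\bibitem{FT} J. Fritz and B. T\'oth, \emph{Derivation of the Leroux system as the hydrodynamic limit of a two-component lattice gas}, Comm. Math. Phys. \textbf{249} (2004), 1--27.

\bibitem{GPV} M. Z. Guo, G. C. Papanicolaou, and S. R. S. Varadhan, \emph{Nonlinear diffusion limit for a system with nearest neighbor interactions}, Comm. Math. Phys. \textbf{118} (1988), 31--59.

\bibitem{Je} L. Jensen, \emph{Large deviations of the asymmetric simple exclusion process in one dimension}, Ph.D. thesis, New York University, 2000.

\bibitem{KR} K. H. Karlsen and N. H. Risebro, \emph{A note on front tracking and the equivalence between viscosity solutions of Hamilton--Jacobi equations and entropy solutions of scalar conservation laws}, Nonlinear Anal. \textbf{50} (2002), 455--469.

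\bibitem{KLS} S. Katz, J. L. Lebowitz, and H. Spohn, \emph{Nonequilibrium steady states of stochastic lattice gas models of fast ionic conductors}, J. Stat. Phys. \textbf{34} (1984), 497--537.

\bibitem{KL} C. Kipnis and C. Landim, \emph{Scaling limits of interacting particle systems}, Springer, Berlin, 1999.

\bibitem{Ko} E. Kosygina, \emph{The behavior of the specific entropy in the hydrodynamic scaling limit}, Ann. Probab. \textbf{29} (2001), 1086--1110.

\bibitem{Kr} S. N. Kruzhkov, \emph{First order quasilinear equations in several independent variables}, Math. USSR Sb. \textbf{10} (1970), 217--243.

\bibitem{LeF} P. G. LeFloch, \emph{Hyperbolic systems of conservation laws: the theory of classical and nonclassical shock waves}, Birkh\"auser, Basel, 2002.

\bibitem{LPT} P.-L. Lions, B. Perthame, and E. Tadmor, \emph{A kinetic formulation of multidimensional scalar conservation laws and related equations}, J. Amer. Math. Soc. \textbf{7} (1994), 169--191.

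\bibitem{Pa} E. Yu. Panov, \emph{Uniqueness of the solution of the Cauchy problem for a first order quasilinear equation with one admissible strictly convex entropy}, Math. Notes \textbf{55} (1994), 517--525.

\bibitem{Re91} F. Rezakhanlou, \emph{Hydrodynamic limit for attractive particle systems on $\mathbb Z^d$}, Comm. Math. Phys. \textbf{140} (1991), 417--448.

\bibitem{Re01} F. Rezakhanlou, \emph{Continuum limit for some growth models II}, Ann. Probab. \textbf{29} (2001), 1329--1372.

\bibitem{SSS} E. Saada, F. Sau, and A. Shapira, \emph{Hydrodynamic limit of the directed exclusion process}, arXiv:2604.08154, 2026.

\bibitem{Se} S. Sethuraman, \emph{Notes on hydrodynamic limits and related topics}, arXiv:2608.20252, 2026.

\bibitem{Ta} L. Tartar, \emph{Compensated compactness and applications to partial differential equations}, Nonlinear analysis and mechanics: Heriot--Watt Symposium, Vol. IV, Pitman, Boston, 1979, pp. 136--212.

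\bibitem{TV} B. T\'oth and B. Valk\'o, \emph{Onsager relations and Eulerian hydrodynamic limit for systems with several conservation laws}, J. Stat. Phys. \textbf{112} (2003), 497--521.

\bibitem{Va} S. R. S. Varadhan, \emph{Large deviations for the asymmetric simple exclusion process}, Stochastic analysis on large scale interacting systems, Adv. Stud. Pure Math., vol. 39, Math. Soc. Japan, Tokyo, 2004, pp. 1--27.

\bibitem{Yau} H.-T. Yau, \emph{Relative entropy and hydrodynamics of Ginzburg--Landau models}, Lett. Math. Phys. \textbf{22} (1991), 63--80.

\end{thebibliography}

\end{document}
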